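\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cl}[Thm]{Claim}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem*{Conj}{Conjectures}
\newcommand{\Cs}{C$^\ast$}
\newcommand{\IC}{\mathbb C}
\newcommand{\IM}{\mathbb M}
\newcommand{\IP}{\mathbb P}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\cu}[1]{\langle #1\rangle}
\DeclareMathOperator{\DF}{DF}
\DeclareMathOperator{\LDF}{LDF}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}

\title[The Blackadar--Handelman conjectures]{The Blackadar--Handelman conjectures and Euler class obstructions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We settle the two conjectures of Blackadar and Handelman on dimension functions.
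Using Euler class obstructions, we construct a simple unital AH algebra of stable rank one which has a unique tracial state but more than one dimension function.
Thus the lower semicontinuous dimension functions need not be dense.
In contrast, the dimension functions on any unital \Cs-algebra form a Choquet simplex.
A variant of the construction gives continuum many non-isomorphic simple AH algebras with the same Elliott invariant and the same first-order theory.
\end{abstract}
\maketitle

\section{Introduction}
Cuntz \cite{Cun} introduced dimension functions to carry the Murray--von Neumann dimension theory over to \Cs-algebras with few projections.
They are the states on the Cuntz semigroup $W(A)$, and for unital $A$ they form a compact convex set $\DF(A)$.
Blackadar and Handelman \cite{BH} identified the subset $\LDF(A)$ of lower semicontinuous dimension functions with the simplex of normalized quasitraces.

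This paper concerns the two conjectures which they made in 1982 about the whole of $\DF(A)$.
\begin{Conj}[\cite{BH}]
Let $A$ be a unital \Cs-algebra.
\begin{enumerate}[(I)]
\item $\LDF(A)$ is dense in $\DF(A)$.
\item $\DF(A)$ is a Choquet simplex.
\end{enumerate}
\end{Conj}
We disprove (I) and prove (II).

The counterexample rests on the mechanism of Villadsen \cite{Vil1}, \cite{Vil2} and R{\o}rdam \cite{Ror}.
One makes an inductive limit simple by point evaluations, and twists them by line bundles over unused coordinates, so that an Euler class survives.
The same mechanism underlies Suzuki's paper \cite{Suz}.
There, enough independent coordinates are reserved for a single obstruction to withstand all translates of a projection under a group.
We reserve coordinates so that an obstruction withstands all \emph{multiples} of a positive element.
Such an obstruction is detected by a dimension function, even when no trace detects it.

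\subsection*{Motivations}
Conjecture (I) was proved for commutative \Cs-algebras in \cite{BH}.
Brown, Perera, and Toms \cite{BPT} proved both conjectures for simple, exact, finite, $\mathcal Z$-stable algebras.
Further cases of (I), under assumptions on comparison, are in \cite{DS} and \cite{APRT2}.
Conjecture (II) was proved by Perera \cite{Per} for algebras of real rank zero and stable rank one.
Antoine, Perera, Robert, and Thiel \cite{APRT1} later proved it for all algebras of stable rank one.

The familiar failures of comparison do not contradict (I).
If $p$ and $q$ are projections in a simple unital AH algebra and $\tau(p)<\tau(q)$ for all tracial states $\tau$, then a multiple of $p$ is subequivalent to the same multiple of $q$.
So no dimension function notices that $p\not\precsim q$.
To get around this, we place infinitely many obstructions of increasing strength under one positive element.
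For other recent uses of characteristic classes in simple \Cs-algebras, see \cite{ELN}, \cite{MZ}, \cite{TomK}.

\subsection*{Main results}
The first theorem shows that (I) fails even for simple nuclear algebras for which $\LDF(A)$ is a single point.
\begin{Thm}\label{Thm:1}
There is a separable unital AH algebra $A$ with the following properties.
\begin{enumerate}[\upshape(i)]
\item $A$ is simple and has stable rank one.
\item $A$ has a unique tracial state $\tau$, so that $\LDF(A)=\{d_\tau\}$.
\item There are $d\in\DF(A)$ and a sequence $(a_l)_l$ in $A_+$ such that $d(a_l)=1$ for all $l$, while $d_\tau(a_l)\to0$.
\end{enumerate}
\end{Thm}
Villadsen's algebras of the first type \cite{Vil1} have stable rank one and many traces.
Those of the second type \cite{Vil2} have a unique trace and higher stable rank.
Our connecting maps combine the two types.
We know of no earlier simple nuclear \Cs-algebra with a unique trace and stable rank one which fails strict comparison (see Remark \ref{Rem:Z}).

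Conjecture (II) holds with no assumption on the algebra.
\begin{Thm}\label{Thm:2}
For every unital \Cs-algebra $A$, the set $\DF(A)$ is a $($possibly empty$)$ Choquet simplex.
\end{Thm}
The proofs in \cite{Per} and \cite{APRT1} establish Riesz interpolation.
We instead show that $\DF(A)$ is a face of the simplex of Sylvester rank functions on the ring $A$.
No characteristic classes are involved in this part.

We can also spread our obstruction over a group (compare \cite{Suz}), in such a way that translations give isomorphisms.
Farah, Hart, Lupini, Robert, Tikuisis, Vignati, and Winter asked whether the Elliott invariant, together with the first-order theory, classifies simple separable unital nuclear \Cs-algebras (\cite{FHL}, Chapter 1; see also \cite{Far}).
The answer is negative.
\begin{Thm}\label{Thm:3}
There are continuum many pairwise non-isomorphic simple separable unital AH algebras with the following properties.
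\begin{enumerate}[\upshape(i)]
\item They have isomorphic Elliott invariants.
\item They are elementarily equivalent.
\item Each of them violates Conjecture {\rm(I)}.
\end{enumerate}
\end{Thm}
The closest earlier result is due to Hirshberg and Phillips \cite{HP}.
They separate AH algebras with the same Elliott invariant and radius of comparison by a comparison invariant attached to $K_0$-classes, and our invariant is of the same kind.
The use of contractible spaces to hide vector bundles from K-theory is due to Toms \cite{Tom}.
The idea of deriving elementary equivalence from the non-smoothness of an isomorphism relation comes from \cite{CCF}.

\section{Preliminaries}
\subsection*{Notations}
For rectangular matrices $x,y$ over a unital \Cs-algebra $A$, we write $x\precsim y$ if $x=\lim_k r_kys_k$ for some matrices $r_k,s_k$.
The matrices $x$, $x^\ast x$, $xx^\ast$ are equivalent for this preorder.
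The classes $\cu{x}$ form the ordered semigroup $W(A)$ under direct sum.
A \emph{dimension function} is an additive order preserving map $d\colon W(A)\to[0,\infty)$ with $d(\cu{1})=1$.
We write $d(x)$ for $d(\cu x)$, and give $\DF(A)$ the topology of pointwise convergence.
For a tracial state $\tau$ and a positive matrix $a$, put $d_\tau(a):=\lim_k\tau(a^{1/k})$.

We write $\IP^N$ for the complex projective space of dimension $N$, and $\theta^s$ for the trivial bundle of rank $s$.
For a Hermitian vector bundle $E$ over a compact space, $\End(E)$ is the \Cs-algebra of its continuous endomorphisms.
For $f\in\End(E)$, let $\hat f$ be the fibrewise normalized trace of $f$.
The tracial states of $\End(E)$ are the maps $f\mapsto\int\hat f\,d\mu$, where $\mu$ is a probability measure.

\subsection*{Facts}
We use the following known results.
\begin{enumerate}[(F1)]
\item Let $a,b$ be positive elements of a \Cs-algebra $B$.
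If $\|a-b\|<\epsilon$, then $(a-\epsilon)_+\precsim b$.
Moreover, $a\precsim b$ if and only if $(a-\epsilon)_+\precsim b$ for all $\epsilon>0$.
In this case, for each $\epsilon>0$ there is $z\in\overline{bB}$ with $z^\ast z=(a-\epsilon)_+$ (\cite{RorU}, Section 2).
In particular, if $a,b$ belong to a finite stage of an inductive limit and $a\precsim b$ in the limit, then $(a-\epsilon)_+\precsim b$ at all sufficiently late stages.
\item If $A$ is exact, then $\LDF(A)$ consists of the functions $d_\tau$, where $\tau$ is a tracial state (\cite{BH}, Theorem II.2.2, and \cite{Haa}).
\item Let $S\subset W(A)$ be a subsemigroup containing $\cu1$.
Every additive order preserving map $S\to[0,\infty)$ sending $\cu1$ to $1$ extends to a dimension function (\cite{BR}, Corollary 2.7).
\item Let $X$ be a finite polyhedron, and let $a,b\in\IM_n(C(X))_+$.
If $\rank a(x)+\dim X<\rank b(x)$ for all $x\in X$, then $a\precsim b$ (\cite{TomC}, Theorem 3.15).
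\end{enumerate}

The next proposition is our version of the Euler class criterion in \cite{Vil2}, \cite{Ror}, \cite{Suz}.
\begin{Prop}\label{Prop:Euler}
Let $I,J$ be disjoint finite sets, and let
\[Y=\prod_{i\in I}\IP^{r-1}\times\prod_{j\in J}\IP^{N_j}.\]
Denote by $L_i$, $L_j$ the pullbacks of the tautological line bundles of the factors.
Let $0\le m_j\le N_j$ for $j\in J$.
If $\bigoplus_{i\in I}L_i$ embeds into $\theta^s\oplus\bigoplus_{j\in J}L_j^{\oplus m_j}$, then $s\ge r|I|$.
\end{Prop}
\begin{proof}
Let $L_i^\perp$ be the complement of $L_i$ in $\theta^r$, and put
\[V:=\bigoplus_{i\in I}L_i^\perp\oplus\bigoplus_{j\in J}L_j^{\oplus m_j}.\]
Write $t_i,t_j$ for the first Chern classes of $L_i,L_j$.
Since $c(L_i^\perp)=(1+t_i)^{-1}$, the Euler class of $V$ is $\pm\prod_it_i^{r-1}\prod_jt_j^{m_j}$, which is nonzero.
Adding the bundles $L_i^\perp$ to both sides of the given embedding, we obtain a bundle $F$ with $\theta^{r|I|}\oplus F\cong\theta^s\oplus V$.
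Then $F$ has the same Chern classes as $V$.
Hence $\rank F\ge\rank V$, that is, $s\ge r|I|$.
\end{proof}

The next lemma turns a sequence of obstructions into a dimension function.
\begin{Lem}\label{Lem:df}
Let $A$ be a unital exact \Cs-algebra with a tracial state.
Let $(b_k)_k$ be positive contractions in $A$ with the following properties.
\begin{enumerate}[\upshape(a)]
\item $\sum_k\sup_\tau d_\tau(b_k)<\infty$.
\item For any integers $0\le j<n$, one has $n\cu{b_k}\not\le j\cu1$ for all large $k$.
\end{enumerate}
Put $a_l:=\sum_{k\ge l}2^{-k}b_k$.
Then $\sup_\tau d_\tau(a_l)\to0$, and there is $d\in\DF(A)$ with $d(a_l)=1$ for all $l$.
In particular $\LDF(A)$ is not dense in $\DF(A)$.
\end{Lem}
\begin{proof}
Subadditivity and lower semicontinuity give $d_\tau(a_l)\le\sum_{k\ge l}d_\tau(b_k)$.
This proves the first assertion.

Fix $l$.
Since $b_k\precsim a_l$ for $k\ge l$, condition (b) shows that $n\cu{a_l}\le j\cu1$ implies $n\le j$.
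Suppose that
\[n\cu{a_l}+m\cu1\le n'\cu{a_l}+m'\cu1.\]
As $a_l\precsim1$, we get $(n+m)\cu{a_l}\le(n'+m')\cu1$, and so $n+m\le n'+m'$.
Thus the map $n\cu{a_l}+m\cu1\mapsto n+m$ is well defined and order preserving.
By (F3), the closed set $\{d\in\DF(A):d(a_l)=1\}$ is non-empty.
These sets decrease with $l$, so they have a common point $d$.
By (F2), this point lies outside the closure of $\LDF(A)$.
\end{proof}

\section{Ingredients of the construction}\label{section:ing}
We define by induction compact connected manifolds $X_n$ and Hermitian bundles $E_n$ of rank $r_n$ over them.
Let $X_0$ be a point and let $E_0:=\IC$.
Given $X_n$, $E_n$, and a point $y_n\in X_n$, the next stage consists of the following data.

\begin{description}
\item[Integers $R_n$, $M_n$, $N_n$]
Choose $R_n$ such that $E_n$ embeds into $\theta^{R_n}$. Put
\[M_n:=2^{n+1}R_nr_n,\qquad N_n:=(n+1)r_n.\]

\item[A bundle $E'_{n+1}$ over $X'_{n+1}:=(X_n\times\IP^{N_n})^{M_n}$]
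Let $E_n^{(i)}$ and $L^{(i)}$ be the pullbacks, from the $i$th factor, of $E_n$ and of the tautological line bundle.
Write $E_n(y_n)$ for the fibre at $y_n$. Put
\[E'_{n+1}:=\bigoplus_{i=1}^{M_n}\Big(E_n^{(i)}\oplus\big(E_n(y_n)\otimes L^{(i)}\big)\Big)\oplus\big(E_n(y_n)\otimes\theta^{R_n}\big).\]
Its rank is $r_{n+1}=(2M_n+R_n)r_n$.

\item[The space $X_{n+1}$ and the bundle $E_{n+1}$]
Let $X_{n+1}$ be the space of tuples $(z,\ell_1,\dots,\ell_{n+1})$, where $z\in X'_{n+1}$ and the $\ell_i$ are arbitrary lines in $E'_{n+1}(z)$.
Let $E_{n+1}$ be the pullback of $E'_{n+1}$.
Since $E'_{n+1}$ contains a trivial line bundle, the map $X_{n+1}\to X'_{n+1}$ has a continuous section.

\item[An embedding $\varphi_n\colon A_n\to A_{n+1}$]
Put $A_n:=\End(E_n)$.
Let $\pi_i\colon X_{n+1}\to X_n$ be the $i$th coordinate map. Define
\begin{equation}\label{eq:phi}
\varphi_n(f):=\bigoplus_{i=1}^{M_n}\Big((f\circ\pi_i)\oplus\big(f(y_n)\otimes1\big)\Big)\oplus\big(f(y_n)\otimes1\big).
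\end{equation}
This is a unital injective $\ast$-homomorphism.

\item[The points $y_n$]
For $m\le n$, let $\pi_{m,n}\colon X_n\to X_m$ be the composite of the first coordinate maps.
It is surjective.
We choose the points so that $\{\pi_{m,n}(y_n):n\ge m\}$ is dense in $X_m$ for every $m$.
To do so, treat one basic open subset of one $X_m$ at each step.

\item[Positive contractions $b_k\in A_k$]
For $1\le i\le k$, let $p_{k,i}\in A_k$ be the projection onto the line $\ell_i$. Put
\[b_k:=\frac1k(p_{k,1}+\dots+p_{k,k}).\]
Then $b_k$ has rank at most $k$ everywhere.
Since $p_{k,i}\le kb_k$, we also have
\begin{equation}\label{eq:lines}
\cu{p_{k,1}\oplus\dots\oplus p_{k,n}}\le n\cu{b_k}\quad\text{for }n\le k.
\end{equation}
\end{description}

The three kinds of summands in (\ref{eq:phi}) have separate roles.
The twisted point evaluations make the trace unique.
The untwisted ones give stable rank one.
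The many coordinate maps make the untwisted point evaluations negligible for the obstruction.

\section{Theorem \ref{Thm:1}}
\begin{proof}[Proof of Theorem \ref{Thm:1}]
Put $A:=\varinjlim(A_n,\varphi_n)$, and regard each $A_n$ as a subalgebra of $A$.

\begin{Cl}\label{Cl:simple}
The \Cs-algebra $A$ is simple and has a unique tracial state.
\end{Cl}
Let $f\in A_m$ be nonzero.
Its image in $A_n$ has $f\circ\pi_{m,n}$ as a diagonal block, so this image is nonzero at $y_n$ for some $n\ge m$.
By (\ref{eq:phi}), the image of $f$ in $A_{n+1}$ vanishes nowhere, and hence is full.
Thus $A$ is simple.

A tracial state exists because every $A_n$ has one.
For self-adjoint $f\in A_n$, the oscillation of $\widehat{\varphi_n(f)}$ is at most $M_n/(2M_n+R_n)\le1/2$ times that of $\hat f$.
Iterating this, we see that all tracial states of $A$ agree on $f$.
This proves Claim \ref{Cl:simple}.

\begin{Cl}\label{Cl:sr}
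The \Cs-algebra $A$ has stable rank one.
\end{Cl}
We use the standard reduction to nilpotent elements; compare \cite{EHT}.
Let $e_1,\dots,e_M,q$ be orthogonal projections with sum $1$ in a \Cs-algebra $B$.
Assume that $e_i\precsim q$ for all $i$, and let $x_i\in e_iBe_i$.
We first show that $\sum_ix_i$ is a limit of invertible elements.

Take $v_i$ with $v_i^\ast v_i=e_i$ and $v_iv_i^\ast\le q$.
Then $u_i:=v_i+v_i^\ast+q-v_iv_i^\ast$ is a unitary of $(e_i+q)B(e_i+q)$, and $(u_ix_i)^2=0$.
So $x_i$ is a limit of invertible elements of this corner.
Therefore each factor in the product
\[\sum_ix_i=\prod_i\Big(x_i+\sum_{h\ne i}e_h\Big)\]
is a limit of invertible elements of $B$, and so is the product.

Now let $f\in A_m$ be non-invertible, and let $\epsilon>0$.
Take a continuous function $g\colon[0,\infty)\to[0,1]$ which is $0$ on $[0,\epsilon/2]$ and $1$ on $[\epsilon,\infty)$.
Then $fg(|f|)$ is within $\epsilon$ of $f$, and it is singular on a non-empty open set.
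Hence, for some $n\ge m$, its image $f'$ in $A_n$ is singular at $y_n$.
Choose a unitary $u$ on $E_n(y_n)$ with $uf'(y_n)\ge0$, and a nonzero vector $\zeta$ in the kernel of $f'(y_n)$.

Multiply the last summand of $\varphi_n(f')$ by $u\otimes1$.
The resulting element is block diagonal for the decomposition of $E_{n+1}$ into the bundles
\[E_n^{(i)},\qquad\IC\zeta\otimes\theta^{R_n},\qquad E_n(y_n)\otimes L^{(i)},\qquad\zeta^\perp\otimes\theta^{R_n}.\]
It is zero on $\IC\zeta\otimes\theta^{R_n}$, and every $E_n^{(i)}$ embeds into this bundle.
So the observation above applies to the sum of the blocks of the first two kinds.
Each remaining block is a constant matrix tensored with an identity, and hence is a limit of invertible elements.
Thus $\varphi_n(f')$ is a limit of invertible elements.
This proves Claim \ref{Cl:sr}.

The next claim is the main point.
\begin{Cl}\label{Cl:obs}
Let $0\le j<n\le k$. If $n\cu{b_k}\le j\cu1$ in $W(A)$, then $nr_k\le j(r_k+1)$.
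\end{Cl}
Put $p:=p_{k,1}\oplus\dots\oplus p_{k,n}$.
Define integers $\mu_m,s_m$ for $m\ge k$ by
\[\mu_k:=1,\quad s_k:=r_k,\quad\mu_{m+1}:=M_m\mu_m,\quad s_{m+1}:=M_ms_m+R_mr_m.\]
For each $m\ge k$, we construct a product $Y_m$ of projective spaces and a continuous map $Y_m\to X_m$ with the following properties.
\begin{itemize}
\item There are $n\mu_m$ distinguished factors of $Y_m$, each equal to $\IP^{r_k-1}$.
The pullback of the range of $p\in\IM_n(A_m)$ contains the sum of their tautological bundles.
\item The pullback of $E_m$ is the sum of $\theta^{s_m}$ and of copies of the tautological bundles of the other factors.
Such a factor $\IP^N$ contributes at most $N/k$ copies.
\end{itemize}

For $m=k$, fix a point of $X'_k$ and the lines $\ell_{n+1},\dots,\ell_k$, and let $\ell_1,\dots,\ell_n$ vary.
This gives a map $Y_k:=(\IP^{r_k-1})^n\to X_k$, along which $E_k$ is trivial.

Given $Y_m$, put $Y_{m+1}:=(Y_m\times\IP^{N_m})^{M_m}$.
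Map it to $X'_{m+1}$ by the product map, and then to $X_{m+1}$ by a section.
The distinguished factors are those of the $M_m$ copies of $Y_m$.
The first property follows from (\ref{eq:phi}).
The second follows from the definition of $E'_{m+1}$, since each new factor contributes $r_m\le N_m/k$ copies.

By (\ref{eq:lines}) and the assumption, $\cu p\le j\cu1$ in $W(A)$.
As $p$ is a projection, its range embeds into $E_m^{\oplus j}$ for some $m\ge k$.
Pull this embedding back to $Y_m$.
Since $j\le k$, Proposition \ref{Prop:Euler} applies and gives
\[js_m\ge r_kn\mu_m.\]
On the other hand,
\[\frac{s_m}{\mu_m}=r_k+\sum_{i=k}^{m-1}\frac{R_ir_i}{\mu_{i+1}}\le r_k+\sum_{i\ge k}\frac{R_ir_i}{M_i}\le r_k+1.\]
These two inequalities prove Claim \ref{Cl:obs}.

Since $r_k\ge2^k$ and $d_\tau(b_k)\le k/r_k$, condition (a) of Lemma \ref{Lem:df} holds.
For fixed $j<n$, the inequality $nr_k\le j(r_k+1)$ fails for large $k$.
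So Claim \ref{Cl:obs} gives condition (b).
The theorem follows from Lemma \ref{Lem:df} and (F2).
\end{proof}

\begin{Rem}\label{Rem:Z}
For large $l$ one has $2d_\tau(a_l)<1$, while $2\cu{a_l}\not\le\cu1$.
Thus $A$ fails strict comparison.
In particular it is not $\mathcal Z$-stable \cite{RorZ}.
\end{Rem}

\section{Theorem \ref{Thm:2}}
We need two lemmas.
Let $R$ be a unital ring.
By a \emph{rank function} on $R$ we mean a Sylvester matrix rank function, not necessarily normalized.
This is a map $\rho$ from rectangular matrices over $R$ to $[0,\infty)$ such that $\rho(0)=0$ and
\begin{gather*}
\rho(xy)\le\min\{\rho(x),\rho(y)\},\qquad\rho(x\oplus y)=\rho(x)+\rho(y),\\
\rho\begin{pmatrix}x&z\\0&y\end{pmatrix}\ge\rho(x)+\rho(y).
\end{gather*}
The rank functions form a convex cone.
We give a cone its algebraic order: $\rho\le\rho'$ if $\rho'-\rho$ belongs to the cone.

The first lemma uses the correspondence between rank functions and additive functions on a functor category.
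For integer-valued functions this correspondence goes back to Crawley-Boevey \cite{CB}.
\begin{Lem}\label{Lem:lattice}
The cone of rank functions on $R$ is a lattice.
\end{Lem}
\begin{proof}
Consider the functions $\delta$ from isomorphism classes of finitely presented right $R$-modules to $[0,\infty)$ which are additive on direct sums and satisfy
\begin{equation}\label{eq:module}
\delta(N)\le\delta(M)\le\delta(L)+\delta(N)
\end{equation}
for every exact sequence $L\to M\to N\to0$.
The formula $\delta(R^n/xR^m)=n\rho(1)-\rho(x)$ is a linear bijection between rank functions and these functions (\cite{Mal}; \cite{Sch}, Chapter 7).
The first inequality in (\ref{eq:module}) is the second one for the sequence $M\to N\to0\to0$.
Non-negativity is the case $N=0$ of the first inequality.

Let $\mathcal C$ be the category of finitely presented additive functors from finitely presented right $R$-modules to abelian groups.
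It is abelian, and its projective objects are the functors $h_M=\Hom(M,-)$ \cite{Aus}.
An exact sequence $L\to M\to N\to0$ gives a resolution
\[0\to h_N\to h_M\to h_L\to F\to0,\]
and by Yoneda's lemma every $F\in\mathcal C$ arises in this way.

Suppose that $\delta$ is real-valued and additive on direct sums.
By Schanuel's lemma and the horseshoe lemma, the Euler characteristic
\[\lambda(F):=\delta(L)-\delta(M)+\delta(N)\]
is well defined and additive on short exact sequences.
It is the only such function with $\lambda(h_M)=\delta(M)$ for all $M$.
It is non-negative exactly when (\ref{eq:module}) holds.
Hence the cone of rank functions is isomorphic to the cone of non-negative additive functions on $\mathcal C$.
On the latter cone, the algebraic order is the pointwise order.

For two such functions $\lambda_1,\lambda_2$, put
\[\lambda(F):=\inf\sum_i\min\{\lambda_1(F_i/F_{i-1}),\lambda_2(F_i/F_{i-1})\},\]
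where the infimum runs over all finite filtrations $0=F_0\subset\dots\subset F_k=F$.
Let $G\subset F$ be a subobject.
Concatenating filtrations gives $\lambda(F)\le\lambda(G)+\lambda(F/G)$.
Conversely, a filtration of $F$ induces filtrations of $G$ and $F/G$, and $F_i/F_{i-1}$ is an extension of their $i$th factors.
Since the minimum of two additive functions is superadditive, the reverse inequality follows.

Thus $\lambda$ is additive, and $0\le\lambda\le\lambda_1,\lambda_2$.
By its definition, $\lambda$ dominates every additive common lower bound of $\lambda_1$ and $\lambda_2$.
So $\lambda$ is their infimum, and $\lambda_1+\lambda_2-\lambda$ is their supremum.
\end{proof}

The second lemma says that one spare copy turns any multiple of a Cuntz comparison into an exact embedding.
\begin{Lem}\label{Lem:exact}
Let $B$ be a unital \Cs-algebra, and let $a,b\in B_+$ satisfy $a\precsim b$.
For every $n\ge1$, there is an $(n+1)\times n$ matrix $x$ with entries in $\overline{bB}$ such that $x^\ast x=a\otimes1_n$.
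\end{Lem}
\begin{proof}
Consider the Hilbert $B$-modules
\[H:=\overline{aB},\qquad H_k:=\overline{(a-1/k)_+B},\qquad E:=\overline{bB}.\]
The $H_k$ increase, and their union is dense in $H$.
By an isometry we mean a $B$-linear map which preserves inner products; it need not be adjointable.
By (F1) and polar decomposition, there are isometries $v_k\colon H_k\to E$.

Fix $k$.
Define isometries $v,w\colon H_{k+1}\to E\oplus E$ by
\[v\zeta:=(v_{k+1}\zeta,0),\qquad w\zeta:=(0,v_{k+2}\zeta).\]
Take a continuous function $g\ge0$ which is $0$ on $[0,1/(k+1)]$ and $1$ on $[1/k,\infty)$.
Then $e:=g(a)$ belongs to $H_{k+1}$, and $e\zeta=\zeta$ for $\zeta\in H_k$.
Let $T$ be the adjointable operator on $E\oplus E$ given by $T\eta:=w(e)\langle v(e),\eta\rangle$.
For $\zeta\in H_k$ we have
\[Tv\zeta=w\zeta,\qquad T^\ast w\zeta=v\zeta,\qquad Tw\zeta=T^\ast v\zeta=0.\]
Hence the unitary $\exp(\frac\pi2(T-T^\ast))$ sends $v\zeta$ to $w\zeta$.
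Composing it with the flip, we get a unitary $u_k$ on $E\oplus E$ such that
\[u_k(v_{k+1}\zeta,0)=(v_{k+2}\zeta,0)\quad\text{for }\zeta\in H_k.\]

Define $V_k\colon H_k^n\to E^{n+1}$ by $V_k(\zeta_1,\dots,\zeta_n):=(v_k\zeta_1,\dots,v_k\zeta_n,0)$.
Let $U_k$ be the unitary on $E^{n+1}$ obtained by applying $u_k$ to the summands $i$ and $n+1$, successively for $i=1,\dots,n$.
On $V_{k+1}(H_k^n)$, the last coordinate is zero again after each step.
Therefore $U_kV_{k+1}=V_{k+2}$ on $H_k^n$.
It follows that the isometries
\[U_1^\ast\cdots U_{k-1}^\ast V_{k+1}|_{H_k^n}\colon H_k^n\to E^{n+1}\]
extend one another.
They define an isometry $\Phi\colon H^n\to E^{n+1}$.
Let the $i$th column of $x$ be $\Phi(0,\dots,a^{1/2},\dots,0)$, with $a^{1/2}$ in the $i$th place.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:2}]
Assume that $\DF(A)$ is non-empty.
It is a compact base of the cone $\mathcal K$ of additive order preserving maps $W(A)\to[0,\infty)$.
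We have to show that $\mathcal K$ is a lattice.

Every $d\in\mathcal K$ is a rank function on $A$.
Indeed, only the last axiom needs proof, and it holds because
\[\begin{pmatrix}1&0\\0&t^{-1}\end{pmatrix}\begin{pmatrix}x&z\\0&y\end{pmatrix}\begin{pmatrix}1&0\\0&t\end{pmatrix}\longrightarrow x\oplus y\quad\text{as }t\to0.\]
So $\mathcal K$ is the cone of those rank functions which are monotone for $\precsim$.

\begin{Cl}\label{Cl:face}
If $d\in\mathcal K$ and $d=\rho+\rho'$ for rank functions $\rho,\rho'$, then $\rho\in\mathcal K$.
\end{Cl}
Suppose first that $x=\lim_kys_k$ for some matrices $s_k$.
Then the block row $z:=(x\ \ y)$ satisfies $z\precsim y$, so $d(z)\le d(y)$.
We also have $\rho(z)\ge\rho(y)$ and $\rho'(z)\ge\rho'(y)$.
Both must be equalities, and hence
\begin{equation}\label{eq:ideal}
\rho(x)\le\rho(z)=\rho(y).
\end{equation}
Using a block column instead, we get $\rho(x)\le\rho(y)$ when $x=\lim_kr_ky$.
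Every matrix $x$ is a limit of matrices $xx^\ast s_k$, and also of matrices $r_kx^\ast x$.
Thus
\begin{equation}\label{eq:star}
\rho(x)=\rho(xx^\ast)=\rho(x^\ast x).
\end{equation}

Now let $a,b$ be positive elements of $B=\IM_m(A)$ with $a\precsim b$.
For $n\ge1$, take $x$ as in Lemma \ref{Lem:exact}.
It is a limit of matrices $(b\otimes1_{n+1})s_k$.
By (\ref{eq:star}) and (\ref{eq:ideal}),
\[n\rho(a)=\rho(x^\ast x)=\rho(x)\le(n+1)\rho(b).\]
Letting $n\to\infty$ gives $\rho(a)\le\rho(b)$.
Together with (\ref{eq:star}), this proves Claim \ref{Cl:face}.

By Claim \ref{Cl:face}, the algebraic order of $\mathcal K$ is the restriction of the order on all rank functions.
For $d_1,d_2\in\mathcal K$, the infimum and supremum given by Lemma \ref{Lem:lattice} are dominated by $d_1+d_2$.
By Claim \ref{Cl:face} again, they belong to $\mathcal K$.
Hence $\mathcal K$ is a lattice.
\end{proof}

\section{Theorem \ref{Thm:3}}
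We now run an untwisted version of the construction over the groups $\Gamma_n:=(\IZ/2)^n$.
It depends on a point $\xi$ of $\Xi:=\prod_{n\ge1}\IZ/2$.
We write $\xi|n\in\Gamma_n$ for the first $n$ coordinates of $\xi$, and identify $\IZ/2$ with $\{0,1\}$ in numerical formulas.
The symbols $X_n$, $r_n$, $M_n$, $y_n$, $b_k$ are defined anew in this section.

\begin{description}
\item[Data independent of $\xi$]
Let $X_1$ be a point, and put $r_1=k_1=\epsilon_0=1$.
Given $X_n,r_n,k_n$, put $c_n:=n!\,k_n$.
Choose a multiple $M_n$ of $n!$ so large that
\[\epsilon_n:=2^nc_n/M_n\le\epsilon_{n-1}/10.\]
Put $r_{n+1}:=M_nr_n$ and
\[X_{n+1}:=X_n^{M_n}\times\operatorname{Cone}\big((\IP^{r_{n+1}-1})^{n+1}\big).\]
This is a contractible finite polyhedron.
Choose a positive multiple $k_{n+1}$ of $k_n$ with $k_{n+1}\ge\dim X_{n+1}$.
Let $\pi_i\colon X_{n+1}\to X_n$ be the coordinate maps, and choose points $y_n\in X_n$ with the density property of Section \ref{section:ing}.

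\item[Algebras $A_n^\xi$]
For $w\in\Gamma_n$, put $\kappa(w):=1$ if $w=\xi|n$, and $\kappa(w):=k_n$ otherwise. Define
\[A_n^\xi:=\bigoplus_{w\in\Gamma_n}C(X_n)\otimes\IM_{\kappa(w)r_n}.\]

\item[Connecting maps]
Let $f=(f_v)_v\in A_n^\xi$, and let $w=(w',\beta)\in\Gamma_n\times\IZ/2$.
The $w$-component of the image of $f$ is the block diagonal matrix with the following blocks:
\begin{itemize}
\item $f_{w'}\circ\pi_i$ for $1\le i\le M_n-(1+\beta)2^nc_n$, each repeated $\kappa(w)/\kappa(w')$ times;
\item $f_v(y_n)$ for $v\in\Gamma_n$, each repeated $(1+\beta)c_n\kappa(w)/\kappa(v)$ times.
\end{itemize}
The multiplicities are integers, because $w=\xi|(n+1)$ implies $w'=\xi|n$.
The sizes add up to $\kappa(w)r_{n+1}$.
\end{description}

\begin{proof}[Proof of Theorem \ref{Thm:3}]
Put $A^\xi:=\varinjlim A_n^\xi$.
The connecting maps are unital and injective, and $A^\xi$ is simple by the argument of Claim \ref{Cl:simple}.

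\begin{Cl}\label{Cl:Ell}
The Elliott invariant of $A^\xi$ does not depend on $\xi$.
\end{Cl}
For $f\in A_n^\xi$, the normalized trace $\hat f$ is a function on $\Gamma_n\times X_n$.
The connecting map sends it to the function
\[\big((w',\beta),z\big)\mapsto\frac1{M_n}\sum_i\hat f(w',\pi_i(z))+\frac{(1+\beta)c_n}{M_n}\sum_{v\in\Gamma_n}\hat f(v,y_n),\]
where $i$ has the range given above.
This formula does not involve $\xi$, so neither does the trace simplex.

Since $X_n$ is contractible, $K_1(A_n^\xi)=0$.
The normalized rank identifies $K_0(A_n^\xi)$ with a subgroup of full rank in $\IQ^{\Gamma_n}$, with the pointwise order and the unit $1$.
The connecting map on $K_0$ is the restriction of
\begin{equation}\label{eq:T}
(T_ng)(w',\beta):=\big(1-(1+\beta)\epsilon_n\big)g(w')+(1+\beta)\epsilon_n2^{-n}\sum_{v\in\Gamma_n}g(v).
\end{equation}
In the standard bases of the $K_0$-groups, all entries of this map are divisible by $n!$.
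Hence $K_0(A^\xi)$ is the ordered group $G:=\varinjlim(\IQ^{\Gamma_n},T_n)$.
The pairing with traces comes from the inclusions $\IQ^{\Gamma_n}\subset C(\Gamma_n\times X_n)$.
This proves Claim \ref{Cl:Ell}.

\begin{Cl}\label{Cl:tail}
If $\xi$ and $\eta$ differ in finitely many coordinates, then $A^\xi\cong A^\eta$.
\end{Cl}
Suppose that they agree after the $n$th coordinate.
For $m\ge n$, translation by $(\eta-\xi)|m$ on $\Gamma_m$ gives an isomorphism $A_m^\xi\to A_m^\eta$.
For $m>n$, this translation does not change the last coordinate $\beta$.
So these isomorphisms intertwine the connecting maps up to permutations of diagonal blocks, which are inner automorphisms.
This proves Claim \ref{Cl:tail}.

We next recover $\xi$ from $A^\xi$, up to countably many possibilities.
Represent $g\in G$ by vectors $g_m\in\IQ^{\Gamma_m}$ with $g_{m+1}=T_mg_m$ for large $m$. Define
\[\sigma_\xi(g):=\lim_mg_m(\xi|m),\qquad t_k(\xi):=\prod_{i\ge k}\big(1-(1+\xi_{i+1})\epsilon_i\big).\]
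The limit exists by (\ref{eq:T}), since $\sum_i\epsilon_i<\infty$.
The map $\sigma_\xi$ is a state on $G$, and $t_k(\xi)\to1$ as $k\to\infty$.

For $k\ge2$, write the points of the cone factor of $X_k$ as $[s,\ell_1,\dots,\ell_k]$, where $0\le s\le1$ and $s=0$ is the vertex.
Let $h_{k,i}\in A_k^\xi$ be $s$ times the projection onto $\ell_i$ in the summand $\xi|k$, and zero in the other summands.
Put $b_k:=\frac1k\sum_ih_{k,i}$.
Then $d_\tau(b_k)\le k/r_k$ for every tracial state $\tau$.

\begin{Cl}\label{Cl:lower}
Let $q$ be a projection over $A^\xi$, and let $n\le k$.
If $n\cu{b_k}\le\cu q$, then $\sigma_\xi([q])\ge nt_k(\xi)$.
\end{Cl}
We may assume that $q$ belongs to a finite stage.
Put $h:=h_{k,1}\oplus\dots\oplus h_{k,n}$.
Then $h\precsim q$, so $(h-1/2)_+\precsim q$ over $A_m^\xi$ for all large $m$.
In the summand $\xi|m$, the image of $h$ has as diagonal blocks its pullbacks along
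\[\mu:=\prod_{i=k}^{m-1}\big(1-(1+\xi_{i+1})\epsilon_i\big)M_i\ge t_k(\xi)\frac{r_m}{r_k}\]
distinct coordinate maps $X_m\to X_k$.

In each of these $\mu$ coordinates, put $s=1$ and let $\ell_1,\dots,\ell_n$ vary.
Keep everything else fixed.
Over the resulting copy of $(\IP^{r_k-1})^{n\mu}$, the sum of the tautological bundles embeds into the range of $q$.
This range is trivial, of rank $[q]_m(\xi|m)\,r_m$.
By Proposition \ref{Prop:Euler}, the rank is at least $r_kn\mu\ge nt_k(\xi)r_m$.
Letting $m\to\infty$ proves Claim \ref{Cl:lower}.

Applying Claim \ref{Cl:lower} to multiples of the unit, we see that $(b_k)_k$ satisfies the hypotheses of Lemma \ref{Lem:df}.
Hence every $A^\xi$ violates Conjecture (I).

Call a projection $q$ over $A^\xi$ \emph{dominant} if there is $\delta>0$ such that $a\precsim q$ for all $a\in A^\xi_+$ with $\sup_\tau d_\tau(a)<\delta$.
This property is preserved by isomorphisms.
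\begin{Cl}\label{Cl:dominant}
If $q$ is dominant, then $\sigma_\xi([q])\ge1$. If $\sigma_\xi([q])>1$, then $q$ is dominant.
\end{Cl}
The first statement follows from Claim \ref{Cl:lower} with $n=1$ and $k\to\infty$.

Suppose that $\sigma_\xi([q])>1$, with $q$ at a finite stage.
The matrices $T_m$ are stochastic and have positive entries.
So there is $\delta>0$ such that $[q]_m>2\delta$ on $\Gamma_m$ for all large $m$.
Let $a\in A_+^\xi$ satisfy $\sup_\tau d_\tau(a)<\delta$, and let $\epsilon>0$.
Take a positive element $a'$ at a finite stage with $\|a-a'\|<\epsilon$, and put $a'':=(a'-2\epsilon)_+$.
By (F1),
\[(a-3\epsilon)_+\precsim a'',\qquad(a'-\epsilon)_+\precsim a.\]

Take a continuous function $g\colon[0,\infty)\to[0,1]$ which is $0$ on $[0,\epsilon]$ and $1$ on $[2\epsilon,\infty)$.
Then $\tau(g(a'))<\delta$ for all tracial states $\tau$ of $A^\xi$.
By weak$^\ast$ compactness, the same holds for all tracial states of $A_m^\xi$ when $m$ is large.
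For such $m$, the normalized rank of $a''$ is less than $\delta$ on $\Gamma_m\times X_m$.

In a summand $w\ne\xi|m$, the rank of $q$ therefore exceeds that of $a''$ by more than $\delta k_mr_m$.
This number is at least $\dim X_m$ for large $m$, so $a''\precsim q$ in that summand by (F4).
In the summand $\xi|m$, the projection $q$ is trivial of rank greater than $r_m$ for large $m$, so $a''\precsim1\precsim q$.
Thus $(a-3\epsilon)_+\precsim q$ for every $\epsilon>0$.
This proves Claim \ref{Cl:dominant}.

\begin{Cl}\label{Cl:countable}
For each $\xi$, there are only countably many $\eta$ with $A^\eta\cong A^\xi$.
\end{Cl}
Let $\alpha\colon A^\xi\to A^\eta$ be an isomorphism.
By Claim \ref{Cl:dominant}, for $g\in G_+$ the inequality $\sigma_\xi(g)>1$ implies $\sigma_\eta(\alpha_\ast g)\ge1$.
Scaling $g$ by positive rationals, we obtain $\sigma_\eta\circ\alpha_\ast\ge\sigma_\xi$ on $G_+$.
By symmetry, equality holds.
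Hence the countable sets $\sigma_\xi(G)$ and $\sigma_\eta(G)$ coincide.

Let $g\in G$ be given by $g_1=(1,-1)\in\IQ^{\Gamma_1}$.
Every $g_m$ changes sign when the first coordinate is changed, so its entries sum to zero.
By (\ref{eq:T}), $\sigma_\eta(g)=\pm t_1(\eta)$.
Thus $t_1(\eta)\in\sigma_\xi(G)$.
Finally,
\[\epsilon_i\le\log\frac{1-\epsilon_i}{1-2\epsilon_i}\le2\epsilon_i,\qquad\sum_{j>i}2\epsilon_j<\epsilon_i.\]
Hence $t_1(\eta)$ determines $(\eta_2,\eta_3,\dots)$.
This proves Claim \ref{Cl:countable}.

It remains to compare the theories.
The algebra $A_n^\xi$ and the connecting maps into it depend only on $\xi|n$.
For each $n$ and each value of $\xi|n$, fix a countable dense subset of the unit ball of $A_n^\xi$.
Let $\mathcal D$ be the set of sections $\xi\mapsto a(\xi)\in A^\xi$ which, for some $n$, depend only on $\xi|n$ and take values in these subsets.
Then $\mathcal D$ is countable, and its values are dense in the unit ball of each $A^\xi$.

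The norm of a $\ast$-polynomial in members of $\mathcal D$ is a locally constant function of $\xi$.
A supremum or infimum over the unit ball may be taken over $\mathcal D$.
By induction on formulas, the value of any sentence in $A^\xi$ is a Borel function of $\xi$.
By Claim \ref{Cl:tail} and Kolmogorov's zero-one law, this function is constant almost everywhere for the Haar measure of $\Xi$.

The theory is determined by countably many sentences.
So there is a conull Borel set $\Xi_0\subset\Xi$ on which the algebras $A^\xi$ are elementarily equivalent.
This set has the cardinality of the continuum.
By Claim \ref{Cl:countable}, it gives continuum many isomorphism classes.
\end{proof}

\begin{Rem}
The last step used only that the theory is a Borel function of $\xi$ with values in a Polish space.
Hence the Elliott invariant remains incomplete after adding any countable family of real-valued invariants which depend on the algebra in a Borel way.
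\end{Rem}

\end{document}
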